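\documentclass[10pt,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\RR{\mathbb{R}}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\Qbar{\overline{\mathbb{Q}}}
\newcommand\cH{\mathcal{H}}
\newcommand\cP{\mathcal{P}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cA{\mathcal{A}}
\newcommand\Ohat{\widehat{\mathcal{O}}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator\Hom{Hom}
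\DeclareMathOperator\End{End}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\Gal{Gal}
\DeclareMathOperator\Frob{Frob}
\DeclareMathOperator\Gr{Gr}
\DeclareMathOperator\id{id}
\numberwithin{equation}{section}

\title[Counting representations of fundamental groups]{Counting representations of fundamental groups of complex varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14F35; 14D20; 14C30; 14G15}
\keywords{Character Varieties, Fundamental Groups, Mixed Hodge Structures, Harmonic Bundles, Finite Fields}

\begin{document}

\begin{abstract}
Let $X$ be a normal complex algebraic variety, of any dimension and not necessarily proper. We prove that, outside finitely many characteristics, the number of absolutely irreducible $n$-dimensional representations of $\pi_1(X,x)$ over $\FF_q$ is given by a polynomial in $q$ which depends only on the Frobenius class of $q$ in a CM field. The same holds for the number of surjections from $\pi_1(X,x)$ onto a Chevalley group $G(\FF_p)$. These are restrictions on the profinite completion of $\pi_1(X,x)$. We obtain them by showing that the character varieties of $X$ have Hodge-Tate cohomology with compact support. The main step describes how this cohomology varies with the eigenvalues of the monodromy at infinity: it changes only along a toric arrangement, and has no monodromy around the walls.
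\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fundamental groups of algebraic varieties}
Let $X$ be a connected normal complex algebraic variety and let $\Gamma:=\pi_1(X,x)$. Serre's problem asks which finitely presented groups arise in this way. One approach is to study, for a reductive group $G$, the representation variety $\Hom(\Gamma,G)$ and the character variety
\[
M(X,G):=\Hom(\Gamma,G)/\!/G .
\]
For general groups these are arbitrary. Kapovich and Millson \cite{KM} showed that every affine variety over $\QQ$ has an open subset which is also open in a character variety of an Artin group. So any general property of $M(X,G)$ is a restriction on $\Gamma$.

Hodge theory provides such properties for the complete local ring $\Ohat_\rho$ at a representation $\rho$. At the monodromy of a variation of Hodge structure on a compact K\"ahler manifold, this ring is quadratic (Goldman-Millson \cite{GM}) and has a mixed Hodge structure (Eyssidieux-Simpson \cite{ES}). For a smooth open variety it is weighted-homogeneous if $\rho$ has finite image \cite{KM}. Lef\`evre \cite{Lef} constructed a mixed Hodge structure (MHS) on $\Ohat_\rho$ at all admissible variations with unipotent monodromy at infinity, with a weighted-homogeneous presentation in the pure case. Bakker-Brunebarbe-Tsimerman \cite{BBT} constructed a mixed twistor structure at every point.

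These restrictions on singularities are automatically satisfied at a smooth point. Our purpose is to give a restriction on the character variety as a whole, and one that can be read on the finite quotients of $\Gamma$.

\subsection{Counting representations}
The number of characters of $\ZZ/3$ over $\FF_q$ already depends on $q$ modulo $3$. The best one can expect in general is therefore the following behaviour.

\begin{definition}
A function $a(q)$ of the prime power $q$ is a \emph{Frobenius polynomial} if there are a finite Galois extension $E/\QQ$ and polynomials $P_\sigma\in\ZZ[t]$, indexed by the conjugacy classes $\sigma$ of $\Gal(E/\QQ)$, such that
\[
a(p^r)=P_{\Frob_p^r}(p^r)
\]
for all but finitely many primes $p$ and all $r\geq1$. We say that it is \emph{split by $E$}.
\end{definition}

\begin{theorem}\label{thm:count}
Let $\Gamma$ be the fundamental group of a connected normal complex algebraic variety.
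\begin{enumerate}
\item For each $n$, the number of isomorphism classes of absolutely irreducible representations $\Gamma\to\GL_n(\FF_q)$ is a Frobenius polynomial split by a CM field.
\item Let $G$ be a simply connected almost simple Chevalley group. There is a Frobenius polynomial $a$, split by a CM field, such that for all large primes $p$ the number of surjections $\Gamma\to G(\FF_p)$ is $|G(\FF_p)|\,a(p)$.
\end{enumerate}
\end{theorem}

This applies in every rank to braid groups, to complements of hyperplane arrangements and of plane curves, and to all projective groups. Normality cannot be dropped, and no smaller class of fields will do (\S~\ref{sec:consequences}).

\subsection{Hodge theory}
A MHS is \emph{Hodge-Tate} if its Hodge numbers $h^{a,b}$ vanish for $a\neq b$. The geometric statement behind Theorem~\ref{thm:count} concerns Deligne's MHS on the cohomology of the character variety itself.

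\begin{theorem}\label{thm:HT}
Let $X$ be a connected normal complex algebraic variety and $G$ a complex reductive group. Then $H^\bullet_c(M(X,G),\QQ)$ is Hodge-Tate. The same holds for each irreducible component of $M(X,G)$, and for the open subset of representations that act irreducibly on each of finitely many given $G$-modules.
\end{theorem}

Polynomial counts or the Hodge-Tate property have been established for particular groups:
\begin{enumerate}
\item For twisted character varieties of compact curves, by Hausel and Rodriguez-Villegas \cite{HRV}, and for punctured curves with generic semisimple local monodromy, by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. The latter conjectured that these varieties are Hodge-Tate, which Mellit proved \cite{Mel}.
\item For free groups and $\GL_n$, by Mozgovoy and Reineke \cite{MR}, and for virtually free groups over suitable finite fields, by Korthauer \cite{Kor}.
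\item For the component of the trivial representation of a nilpotent group, by Florentino, Lawton and Silva \cite{FLS}.
\end{enumerate}
These works use the explicit structure of the group, and most of them give formulas. No such structure is available for a general $X$, and we obtain no formula.

\subsection{Results on the monodromy at infinity}
Choose an affine curve $C\to X$ whose fundamental group surjects onto $\Gamma$. The ordered eigenvalues of a representation around the punctures of $C$ form a point of a torus $T$. This gives a morphism $f:\widetilde Z\to T$ from a finite cover of $Z=M(X,G)$. Its fibres are the character varieties with prescribed eigenvalues at infinity.

\begin{theorem}\label{thm:walls}
There is a finite arrangement of unitary translates of subtori of $T$ such that, on each stratum, the sheaves $R^if_!\ZZ$ are local systems that extend to local systems on the closure of the stratum. All fibres of $f$ have Hodge-Tate cohomology with compact support.
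\end{theorem}

Here is the method. On a compact curve, multiplying the Higgs field by $\lambda\in S^1$ defines a circle action on the character variety, and $\lambda=-1$ acts as $\kappa:\rho\mapsto{}^t\bar\rho^{-1}$ (Hitchin \cite{Hit}, Simpson \cite{Si92}). An antiregular involution exchanges the Hodge filtration with its conjugate, so if it acts trivially on cohomology then the cohomology is Hodge-Tate.

On an open curve this argument fails, because rotating the Higgs field moves the eigenvalues at infinity. In rank one on $\CC^*$ the character variety is $\CC^*$, the rotation by $\lambda$ is $\mu\mapsto\mu|\mu|^{\Re\lambda-1}$, and $\kappa$ acts by $-1$ on $H^\bullet_c$. The rotations do not form a group action, and for $\lambda=\pm i$ they are neither proper nor injective. Moreover, to know the fibres of $f$ would not be enough: a local system with finite monodromy on $\CC^*\setminus\{1\}$ can carry the cohomology of a Fermat curve.

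We prove in \S~\ref{sec:rotation} that the rotation is nevertheless continuous on the whole character variety, and is an isotopy for $\Re\lambda>0$. The isotopy forces the singularities of $R^if_!\ZZ$ to lie on a toric arrangement. Over unitary eigenvalues the rotation is a circle action, so $\kappa$ acts trivially there. Since $\kappa$ exchanges the two ways of going around a wall, the monodromy around the wall is trivial. This gives Theorems~\ref{thm:walls} and~\ref{thm:HT} in \S~\ref{sec:MHS}. We pass to finite fields in \S~\ref{sec:Galois} and prove Theorem~\ref{thm:count} in \S~\ref{sec:application}.

Several steps have precedents. Continuity of the rotation is due to Mochizuki along one orbit \cite{Mo06}, and to \cite{BBT} for unipotent local monodromy. Our comparison maps are of the kind used by Jost and Zuo \cite{JZ}. The use of a real dilation to produce translates of subtori comes from the rank one theory of Simpson and Arapura \cite{Si93,Ara}. Theorem~\ref{thm:walls} is related to the local constancy found by Mellit for generic eigenvalues on curves \cite{Mel}, and to Nakajima's construction of Weyl group actions for quiver varieties \cite{Nak}. The passage from Hodge numbers to Galois representations follows an idea of Kisin and Wortmann \cite{KW}.

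We make no claim about the finitely many excluded characteristics, about the number of non-semisimple representations, or about non-algebraic quasi-K\"ahler manifolds.

\section{Reminder on harmonic bundles}\label{sec:harmonic}

\subsection{Character varieties}\label{sec:charvar}
We realize $G$ as an algebraic subgroup of $\GL_n(\CC)$ stable under $g\mapsto g^*={}^t\bar g$. It need not be connected. Then $K:=G\cap U(n)$ is a maximal compact subgroup, and $G$ contains the positive square root of each of its positive self-adjoint elements. Character varieties are given their reduced structure. Their points are the $G$-conjugacy classes of \emph{semisimple} representations, that is, those with reductive Zariski closure \cite{Ric}. Any compact subset is the image of a compact set of semisimple representations, because the Kempf-Ness set maps properly onto the quotient \cite{Sch}. The formula
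\[
\kappa(\rho)(\gamma):=(\rho(\gamma)^*)^{-1}
\]
defines an antiregular involution of the character variety.

Let $C=\overline C\setminus D$ be a smooth connected affine curve with base point $x$, and $(\widetilde C,\tilde x)$ its universal cover. For $j\in D$ let $\gamma_j$ be a loop around $j$. We put
\[
M:=M(C,G).
\]
Since $\pi_1(C,x)$ is free, $M$ is a quotient of a power of $G$. So it is normal.

\subsection{Tame harmonic bundles}
Let $\cP=\GL_n(\CC)/U(n)$ be the space of hermitian metrics on $\CC^n$, and $o$ the standard one. This is a symmetric space of non-positive curvature. We normalize it so that $t\mapsto e^{tA}o$ has speed $|A|=(\operatorname{tr}AA^*)^{1/2}$ for $A$ self-adjoint.

A metric $h$ on a flat bundle $(\mathcal V,\nabla)$ with monodromy $\rho$ is a $\rho$-equivariant map $u:\widetilde C\to\cP$. Write $\nabla=\nabla_h+\Psi$ with $\nabla_h$ unitary and $\Psi$ self-adjoint, and $\Psi=\theta+\theta^*$ with $\theta$ of type $(1,0)$. Then $|du|=|\Psi|$. The map $u$ is harmonic if and only if $\theta$ is holomorphic for $\nabla_h^{0,1}$. In this case, for $|\lambda|=1$, the connection
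\begin{equation}
\nabla^\lambda:=\nabla_h+\lambda\theta+\bar\lambda\theta^*
\end{equation}
is flat, and $h$ is harmonic for it with Higgs field $\lambda\theta$.

Near a puncture write $\theta=A\,dz/z$. The harmonic bundle is \emph{tame} if the characteristic polynomial of $A$ extends holomorphically to $z=0$ at every puncture. We call its roots at $z=0$ the \emph{residual eigenvalues}.

A \emph{filtered local system} has at each puncture a monodromy-invariant decreasing filtration indexed by $\RR$. Its degree is the sum of all the jumps, counted with multiplicity. Stability is defined with sub-local systems and their induced filtrations.

\begin{theorem}[{Simpson \cite[Theorem~1, Main Theorem, table in the Synopsis]{Si90}}]\label{thm:Simpson}
Tame harmonic bundles on $C$ have the following properties.
\begin{enumerate}
\item Near a puncture, $|[A,A^*]|_h=O(\lvert\log|z|\rvert^{-2})$.
\item Put a flat section in the step $\beta$ if its norm along a ray is $O(|z|^{\beta-\varepsilon})$ for all $\varepsilon>0$. The filtered local systems obtained in this way are exactly the direct sums of stable ones of degree zero.
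\item The metrized holomorphic bundle $(\mathcal V,\nabla_h^{0,1},h)$ has parabolic weights $a\in[0,1)$ at each puncture, and the residue of $\theta$ acts on the graded pieces. This gives $n$ pairs $(a,\alpha)$, where the $\alpha$ are the residual eigenvalues. The $n$ pairs formed by a jump of the filtered local system and an eigenvalue of the monodromy on the corresponding graded piece are
\begin{equation}\label{eq:table}
(\beta,\mu)=\bigl(-2\Re\alpha,\ \exp(-2\pi ia+4\pi\Im\alpha)\bigr).
\end{equation}
\end{enumerate}
\end{theorem}

Replacing $\theta$ by $\lambda\theta$ replaces $(a,\alpha)$ by $(a,\lambda\alpha)$.

We record a consequence of (1). At each point choose a unitary basis in which $A=\Delta+N$, with $\Delta$ diagonal and $N$ strictly upper triangular. The sum of the first $k$ diagonal entries of $[A,A^*]$ is $\sum_{i\leq k<j}|N_{ij}|^2$. Hence
\begin{equation}\label{eq:N}
|N|=O(\lvert\log|z|\rvert^{-1}).
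\end{equation}
In particular $A$ is bounded, so the growth estimates in (2) are uniform in the ray.

\subsection{Residual eigenvalues on a real line}
We say that a tame harmonic bundle has \emph{direction} $\lambda\in S^1$ if all its residual eigenvalues lie in $i\lambda\RR$. Direction $1$ is Mochizuki's pure imaginary condition. Each direction is preserved by sums, tensor products and duals. For $\lambda\neq\pm i$, formula~\eqref{eq:table} shows that a bundle has direction $\lambda$ if and only if all its pairs $(\beta,\mu)$ satisfy
\begin{equation}\label{eq:tau}
\beta=\tau\log|\mu|,\qquad \tau:=\frac{\Im\lambda}{2\pi\Re\lambda}.
\end{equation}

\begin{lemma}\label{lem:flat}
Let $\lambda\neq\pm i$.
\begin{enumerate}
\item A global flat section $e$ of a harmonic bundle of direction $\lambda$ is killed by $\theta$, $\theta^*$ and $\nabla_h$.
\item Two harmonic metrics $h,h'$ of direction $\lambda$ on the same flat bundle have the same $\Psi$, and $h'=h(S\,\cdot,\cdot)$ with $S$ flat.
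\end{enumerate}
\end{lemma}

\begin{proof}
(1) Assume $e\neq0$. We have $\nabla_he=-\Psi e$, and harmonicity says that $\Psi$ has zero divergence. So $d|e|^2=-2\langle\Psi e,e\rangle$ and the Laplacian of $|e|^2$ is $4|\Psi e|^2$. By Cauchy-Schwarz, $\log|e|$ is subharmonic. At a puncture, $e$ gives an eigenvector with eigenvalue $1$ in some graded piece, whose jump is $0$ by~\eqref{eq:tau}. Thus $|e|=O(|z|^{-\varepsilon})$ for all $\varepsilon>0$, and $\log|e|$ extends to a subharmonic function on $\overline C$. It is therefore constant, and $\Psi e=0$.

(2) Apply (1) to the identity, viewed as a flat section of $\Hom((\mathcal V,h),(\mathcal V,h'))$. This gives $\Psi=\Psi'$ and $\nabla_h=\nabla_{h'}$, so $S$ is parallel for $\nabla_h$. It commutes with $\Psi$, because $\Psi$ is self-adjoint for both metrics. So it is flat.
\end{proof}

Let $\cH$ be the space of pairs $(\rho,u)$, where $\rho:\pi_1(C,x)\to G$ and $u:\widetilde C\to G\cdot o$ is a tame $\rho$-equivariant harmonic map with $u(\tilde x)=o$. Convergence means convergence of $\rho$, and $\mathcal C^\infty$ convergence of $u$ on compact sets. The group $K$ acts on $\cH$.

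In the flat trivialization over $\widetilde C$, the forms $\theta$ and $\theta^*$ take values in the Lie algebra of $G$. So the parallel transport of $\nabla^\lambda$ lies in $G$, and trivializing $\nabla^\lambda$ from $\tilde x$ gives a new point $(\rho_\lambda,u_\lambda)$ of $\cH$. This is a continuous action of $S^1$ commuting with $K$, and $\rho_\lambda$ is real analytic in $\lambda$. Let $\cH^\lambda\subset\cH$ be the subset of direction $\lambda$. Then $\cH^\lambda=\lambda\cdot\cH^1$.

\begin{proposition}\label{prop:bijection}
For $\lambda\neq\pm i$, the points of $\cH^\lambda$ have semisimple monodromy, and $\cH^\lambda/K\to M$ is bijective.
\end{proposition}

\begin{proof}
A local system has exactly one filtration satisfying~\eqref{eq:tau}: the generalized eigenspace of $\mu$ gets the weight $\tau\log|\mu|$. This is compatible with sub-local systems. Its degree is $\tau\sum_j\log|\det\rho(\gamma_j)|$, which is zero because $\sum_j\gamma_j=0$ in homology. So this filtered local system is a sum of stable ones of degree zero exactly when $\rho$ is semisimple. By Theorem~\ref{thm:Simpson}, this is the condition for the existence of a harmonic map $u:\widetilde C\to\cP$ of direction $\lambda$.

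For surjectivity, let $\rho$ be semisimple with Zariski closure $H\subset G$, and take such a $u$. A reductive group is the stabilizer of its invariant tensors \cite[Proposition~3.1]{Del}. By Lemma~\ref{lem:flat} these tensors are killed by $\Psi$. So $\Psi$ takes values in the Lie algebra of $H$, and parallel transport for $\nabla_h=\nabla-\Psi$ shows that $u(\widetilde C)\subset H\cdot u(\tilde x)$.

The same lemma shows that $\nabla_h+\Psi$ and $\nabla_h-\Psi$ have the same flat tensors. The monodromy of the second connection is the inverse adjoint of $\rho$ for the metric $u(\tilde x)$. So $H$ is stable under this adjoint, and the stabilizer $K_H$ of $u(\tilde x)$ in $H$ is compact and Zariski dense. Choose $g\in G$ with $K_H\subset gKg^{-1}$. The metrics $u(\tilde x)$ and $go$ are both $K_H$-invariant, so $go=b\,u(\tilde x)$ for some $b\in\GL_n(\CC)$ commuting with $K_H$, hence with $H$. Then $bu$ is $\rho$-equivariant with values in $Hg\cdot o$, and $(g^{-1}\rho g,\,g^{-1}bu)\in\cH^\lambda$.

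For injectivity, let $(\rho,u)$ and $(\rho',u')$ have the same image, so that $\rho=g\rho'g^{-1}$ with $g\in G$. By Lemma~\ref{lem:flat} the metrics $u$ and $gu'$ differ by a flat endomorphism $S$. Evaluating at $\tilde x$ gives $S=(gg^*)^{-1}\in G$. So $S^{1/2}$ lies in $G$, commutes with $\rho$ and sends $gu'$ to $u$. Then $S^{1/2}g$ fixes $o$, hence lies in $K$, and it sends $(\rho',u')$ to $(\rho,u)$.
\end{proof}

\section{The rotation on open curves}\label{sec:rotation}

\subsection{An energy estimate}
When an eigenvalue at infinity is not unitary, all equivariant maps have infinite energy. We need a bound on compact subsets which is uniform when eigenvalues and Jordan blocks vary. Write $\cE(u,\Omega):=\int_\Omega|du|^2$.

\begin{proposition}\label{prop:energy}
Let $\Omega\subset C$ and $R\subset\Hom(\pi_1(C,x),\GL_n(\CC))$ be compact. Then $\cE(u,\Omega)$ is bounded, uniformly over all $\rho\in R$ and all $\rho$-equivariant tame harmonic maps $u$ of direction $1$.
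\end{proposition}

\begin{proof}
Identify disjoint neighbourhoods of the punctures with half-cylinders $y\geq0$, by $z=e^{-y+i\varphi}$. Let $C_L\subset C$ be the complement of the regions $y>L$. For $g\in\GL_n(\CC)$ with eigenvalues $\mu_i$ put $\ell(g):=(\sum\log^2|\mu_i|)^{1/2}$. The distance $d(o,go)$ is given by the same formula with singular values in place of eigenvalues. By Weyl's inequalities, $d(p,gp)\geq\ell(g)$ for all $p\in\cP$. Hence, with $\Lambda:=\frac1{2\pi}\sum_j\ell(\rho(\gamma_j))^2$,
\begin{equation}\label{eq:lower}
\cE(u,C_L\setminus C_r)\geq(L-r)\Lambda\qquad(0\leq r\leq L).
\end{equation}

\emph{Step 1: the radial derivative of $u$.} We have $|\partial_yu|=|A+A^*|\leq|\Delta+\Delta^*|+2|N|$. The residual eigenvalues are imaginary, so the first term is $O(e^{-y/n})$. By~\eqref{eq:N},
\begin{equation}\label{eq:radial}
|\partial_yu|=O(1/y).
\end{equation}
The constant here may depend on $u$.

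\emph{Step 2: a comparison map.} We construct a locally Lipschitz $\rho$-equivariant map $v$ such that
\begin{equation}\label{eq:upper}
|\partial_yv|\leq\frac{c}{1+y},\qquad \cE(v,C_L)\leq c+L\Lambda\quad\text{for all }L\geq0,
\end{equation}
where $c$ denotes constants depending only on $R$ and the curve.

At the puncture $j$ write $g:=\rho(\gamma_j)=kbk^{-1}$ with $k$ unitary and $b$ upper triangular. Put
\[
a(y):=k\cdot\operatorname{diag}\bigl((1+y)^{-2},(1+y)^{-4},\dots,(1+y)^{-2n}\bigr),\qquad p(y):=a(y)\,o .
\]
Then $p(0)=o$ and $|p'(y)|\leq c/(1+y)$. The matrix $a(y)^{-1}ga(y)$ is triangular with the same diagonal as $b$, and its other entries are bounded by $c/(1+y)^2$. It stays in a compact subset of $\GL_n(\CC)$, so
\[
d(p(y),g\,p(y))\leq\ell(g)+c/(1+y)^2 .
\]
Let $v(y,\cdot)$, on $0\leq\varphi\leq2\pi$, be the geodesic from $p(y)$ to $g\,p(y)$, and extend by equivariance. Convexity of the distance gives $|\partial_yv|\leq|p'(y)|$. So the energy of $v$ on $0\leq y\leq L$ is at most $c+L\,\ell(g)^2/2\pi$.

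To extend $v$ over $C_0$, cut $C_0$ into triangles so that each boundary circle is one edge. Send the vertices equivariantly to the orbit of $o$ and the edges to geodesics, and fill the triangles by geodesic cones. The Lipschitz constant is controlled by finitely many distances $d(o,\rho(\gamma)o)$. This proves~\eqref{eq:upper}.

\emph{Step 3: comparison.} The energy on $C_L$ is convex along the geodesic homotopy from $u$ to $v$. Since $u$ is harmonic, its first variation at $u$ is a boundary term. This gives
\[
\cE(u,C_L)\leq\cE(v,C_L)+2\int_{\partial C_L}|\partial_yu|\;d(u,v)\,d\varphi .
\]
By~\eqref{eq:radial} and~\eqref{eq:upper} we have $d(u,v)=O(\log L)$ on $\partial C_L$, so the integral tends to $0$ as $L\to\infty$. Subtract~\eqref{eq:lower} and let $L\to\infty$. We get $\cE(u,C_r)\leq c+r\Lambda$, which no longer involves the constant of Step 1.
\end{proof}

\begin{corollary}\label{cor:homeo}
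The bijection $\cH^1/K\to M$ is a homeomorphism.
\end{corollary}

\begin{proof}
It is continuous, so it suffices to show that $\cH^1\to M$ is proper. Take a sequence $(\rho_k,u_k)$ over a compact subset of $M$. The $\rho_k$ are semisimple, hence conjugate to elements of a fixed compact set (\S~\ref{sec:charvar}). Energy is invariant under conjugation, so the $u_k$ have locally bounded energy. As $\cP$ has non-positive curvature, the Bochner formula and elliptic regularity bound all their derivatives on compact sets.

Since $u_k(\tilde x)=o$ and $\rho_k(\gamma)o=u_k(\gamma\tilde x)$, a subsequence of $(\rho_k,u_k)$ converges to a representation with an equivariant harmonic map. The coefficients of the characteristic polynomials of the $\theta_k$ converge locally uniformly on $C$. They lie in the finite-dimensional spaces $H^0(\overline C,\Omega^1_{\overline C}(D)^{\otimes i})$, so they converge there. Hence the limit is tame of direction $1$.
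\end{proof}

\subsection{The rotation and its properties}
For $m\in M$ choose $(\rho,u)\in\cH^1$ over $m$, and define $\Phi_\lambda(m)\in M$ as the image of $\rho_\lambda$. For $s\in\RR$ define the dilation of $\CC^*$
\[
\delta_s(\mu):=\mu\,|\mu|^{s-1}.
\]
Let $I\subset S^1$ be the open arc $\Re\lambda>0$.

\begin{theorem}\label{thm:rotation}
The map $\Phi:M\times S^1\to M$ is continuous, and real analytic in $\lambda$. Furthermore:
\begin{enumerate}
\item $\Phi_1=\id$ and $\Phi_{-1}=\kappa$.
\item The eigenvalues of $\gamma_j$ in $\Phi_\lambda(m)$ are the images under $\delta_{\Re\lambda}$ of its eigenvalues in $m$.
\item On the subset where all these eigenvalues have modulus $1$, $\Phi$ is an action of $S^1$.
\item The map $\Theta:(m,\lambda)\mapsto(\Phi_\lambda(m),\lambda)$ is a homeomorphism of $M\times I$.
\end{enumerate}
\end{theorem}

\begin{proof}
Continuity follows from Corollary~\ref{cor:homeo}. Part (1) holds because $\nabla_h-\Psi$ has monodromy $(\rho^*)^{-1}$. Part (2) is formula~\eqref{eq:table}, since $\Im(\lambda\alpha)=\Re\lambda\cdot\Im\alpha$ for $\alpha$ imaginary. In case (3) all residual eigenvalues vanish, so the whole circle orbit lies in $\cH^1$.

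For (4), $\Theta$ is a continuous bijection by Proposition~\ref{prop:bijection}. It preserves $B:=M_0\times I$ for each connected component $M_0$ of $M$. We prove that it is open, by a form of invariance of domain. Let $e$ be the real dimension of $B$. Since $M_0$ is normal, the smooth part of any connected open set $V\subset B$ is connected, with complement of codimension at least $2$. So the Borel-Moore homology $H^{BM}_e(V,\QQ)$ is a line, spanned by the fundamental class, which has non-zero restriction to every non-empty open subset of $V$.

Let $U$ be a relatively compact open neighbourhood of $b\in B$. Choose a connected open neighbourhood $V$ of $\Theta(b)$ that misses $\Theta(\partial U)$, and let $U':=U\cap\Theta^{-1}(V)$. Then $\Theta:U'\to V$ is proper and injective, hence a closed embedding. With $V':=V\setminus\Theta(U')$ we get an exact sequence
\[
0=H^{BM}_{e+1}(V')\longrightarrow H^{BM}_e(U')\longrightarrow H^{BM}_e(V)\longrightarrow H^{BM}_e(V').
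\]
As $H^{BM}_e(U')\neq0$, the fundamental class of $V$ restricts to zero on $V'$. So $V'$ is empty and $V\subset\Theta(U)$.
\end{proof}

\section{Varieties of higher dimension}\label{sec:higher}

\subsection{Rotation-stable subsets}
The variety $X$ will enter only through the following property of its character variety.

\begin{definition}
A subset $Z\subset M$ is \emph{rotation-stable} if it is Zariski closed and $\Phi_\lambda(Z)\subset Z$ for all $\lambda\in S^1$.
\end{definition}

Finite unions and intersections of rotation-stable subsets are rotation-stable.

\begin{lemma}\label{lem:stable}
Let $Z$ be rotation-stable. Then so is each irreducible component $Z_0$ of $Z$. For $\lambda\in I$, the map $\Phi_\lambda$ is a homeomorphism of $Z$ onto itself.
\end{lemma}

\begin{proof}
Let $m\in Z_0$ lie on no other component. Then $\Phi_\lambda(m)\in Z_0$ for $\lambda$ close to $1$, and hence for all $\lambda$ by analyticity. Such points are dense in $Z_0$, so $Z_0$ is rotation-stable.

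Let $\lambda\in I$. By Theorem~\ref{thm:rotation}(4), $\Phi_\lambda:Z\to Z$ is a closed embedding, properly homotopic to the identity. So it fixes the fundamental class of each component $Z_0$ in $H^{BM}_\bullet(Z)$. This class therefore restricts to zero on the open set $Z\setminus\Phi_\lambda(Z)$. But it has non-zero restriction to every open set meeting $Z_0$. Hence $Z_0\subset\Phi_\lambda(Z)$.
\end{proof}

Let $V$ be a non-zero algebraic representation of $G$. The representations that act reducibly on $V$ form a closed $G$-invariant set. We denote its image by $Z_V\subset M$. Whether $\rho$ acts irreducibly on $V$ depends only on its character on $V$, hence only on its image in $M$.

\begin{lemma}\label{lem:reducible}
The subset $Z_V$ is rotation-stable.
\end{lemma}

\begin{proof}
Let $(\rho,u)\in\cH^1$ lie over $Z_V$. As $\rho$ is semisimple, it commutes with a non-scalar $e\in\End(V)$. The $G$-module $\End(V)$ embeds in a sum of tensor products of $\CC^n$ and its dual. By Lemma~\ref{lem:flat}, the flat section defined by $e$ is flat for every $\nabla^\lambda$. So $\rho_\lambda$ commutes with $e$, and acts reducibly on $V$.
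\end{proof}

\subsection{Restriction to a curve}\label{sec:curve}
Let $X$ be a connected normal variety of positive dimension. By Chow's lemma and resolution of singularities there is a proper birational morphism $X'\to X$ with $X'$ smooth and quasi-projective. Its fibres are connected because $X$ is normal, so $\pi_1(X')\to\pi_1(X)$ is surjective. By the Lefschetz theorem \cite[II.5.1]{GMac}, a general one-dimensional linear section $C$ of a dense affine open subset of $X'$ gives a surjection $\pi_1(C)\to\pi_1(X')$. Thus $M(X,G)$ is a closed subvariety of $M=M(C,G)$.

We use the theorem of Jost-Zuo and Mochizuki \cite{JZ,Mo04}: a semisimple flat bundle on $X'$ has a tame pure imaginary pluriharmonic metric. The associated connections $\nabla^\lambda$ are flat on $X'$, and the restriction to $C$ is tame and pure imaginary \cite[Lemma~7.1]{Mo04}.

\begin{proposition}\label{prop:X}
The subset $M(X,G)\subset M$ is rotation-stable.
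\end{proposition}

\begin{proof}
Let $(\rho,u)\in\cH^1$, with $\rho$ factoring through $\pi_1(X)$. Choose a pluriharmonic metric $h'$ on $X'$ as above. By Lemma~\ref{lem:flat}(2), $u$ and $h'|_C$ define the same connections $\nabla^\lambda$ on $C$. So $\rho_\lambda$ factors through $\pi_1(X')$.

Let $F$ be a fibre of $X'\to X$. The connection $\nabla$ is trivial near $F$. For a flat section $e$ near $F$, the function $|e|^2_{h'}$ is plurisubharmonic, by the computation in Lemma~\ref{lem:flat}. It is therefore constant on the compact connected set $F$. So $h'$ is constant along $F$ in a flat frame. Hence $\theta$ and $\theta^*$ pull back to zero on a resolution of each component of $F$, and $\nabla^\lambda$ has the same parallel transport as $\nabla$ along $F$. Thus the local system of $\nabla^\lambda$ is trivial on all fibres. As $X'\to X$ is proper with connected fibres, it descends to $X$.
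\end{proof}

\section{Mixed Hodge structures}\label{sec:MHS}

\subsection{Unitary eigenvalues}
Let $T:=(\CC^*)^{n\times D}$. The dilations $\delta_s$ act on it coordinatewise, and we put $\kappa:=\delta_{-1}$. The fixed points of $\kappa$ are the \emph{unitary} points, whose coordinates have modulus $1$.

Fix a rotation-stable subset $Z\subset M$, and let
\[
\widetilde Z:=\bigl\{(m,t)\in Z\times T\bigm| t_{1,j},\dots,t_{n,j}\text{ are the eigenvalues of }\gamma_j\text{ in }m,\text{ for all }j\in D\bigr\}.
\]
Let $f:\widetilde Z\to T$ be the projection, with fibres $Z_t$. By Theorem~\ref{thm:rotation}(2), the rotation lifts to $\widetilde Z$ as $(\Phi_\lambda,\delta_{\Re\lambda})$. The sheaves $\cF^i:=R^if_!\ZZ$ are constructible, with stalks $H^i_c(Z_t,\ZZ)$. Taking $\lambda=-1$ shows that they are $\kappa$-equivariant. Taking $\lambda\in I$ and using Lemma~\ref{lem:stable} shows that
\begin{equation}\label{eq:conic}
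\delta_s^*\cF^i\simeq\cF^i\qquad(0<s\leq1).
\end{equation}

\begin{lemma}\label{lem:unitary}
If $t$ is unitary, then $\kappa$ acts trivially on $H^i_c(Z_t,\ZZ)$, and $H^i_c(Z_t,\QQ)$ is Hodge-Tate.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:rotation}(3), $\kappa$ belongs to a continuous action of $S^1$ on $Z_t$. So it is properly homotopic to the identity. On the other hand, $\kappa$ is an algebraic isomorphism from $Z_t$ to its conjugate variety. So the $\CC$-linear map $\kappa^*$ exchanges the Hodge filtration $F$ of $H^i_c(Z_t,\CC)$ with $\overline F$. Thus $F=\overline F$, and on each $\Gr^W_k$ we get $H^{a,b}=H^{b,a}$ as subspaces. They vanish unless $a=b$.
\end{proof}

\subsection{Walls and their monodromy}
A \emph{unitary coset} is the translate of a subtorus of $T$ by a unitary point. It is stable under all $\delta_s$, and its unitary points are Zariski dense in it.

\begin{lemma}\label{lem:cosets}
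Let $Y\subset T$ be Zariski closed with $\delta_s(Y)\subset Y$ for $0<s\leq1$. Then its irreducible components are unitary cosets.
\end{lemma}

\begin{proof}
Write a point of $Y$ as $\zeta\exp(b)$ with $\zeta$ unitary and $b$ real. The Zariski closure of the arc $\zeta\exp(sb)$, $0<s\leq 1$, is a unitary coset contained in $Y$. So $Y$ is covered by the countably many sets
\[
Y_{T'}:=\{y\mid yT'\subset Y\text{ and the image of }y\text{ in }T/T'\text{ is unitary}\},
\]
where $T'$ runs over the subtori. They are closed in the usual topology. Let $Y_0$ be a component of $Y$. By Baire's theorem, some $Y_{T'}$ contains a non-empty connected open subset of the smooth locus of $Y_0$. On it the holomorphic map to $T/T'$ has unitary values, so is constant. Then $Y_0\subset\zeta T'\subset Y$ for some unitary $\zeta$, and $Y_0=\zeta T'$.
\end{proof}

\begin{lemma}\label{lem:extension}
Let $Y$ be a unitary coset and $U\subset Y$ the complement of finitely many smaller ones. Let $\mathbb L$ be a $\kappa$-equivariant local system on $U$, such that $\kappa$ acts trivially on the stalks at unitary points. Then $\mathbb L$ extends to a local system on $Y$ with the same property.
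\end{lemma}

\begin{proof}
The kernel of the surjection $\pi_1(U)\to\pi_1(Y)$ is normally generated by small loops around the removed cosets of codimension one. Let $Y'$ be one of them, and $\zeta\in Y'$ a unitary point lying on no other removed coset. Choose a cocharacter $\eta$ such that the small disc
\[
z\longmapsto\zeta\,\eta(e^{iz}),\qquad|z|\leq\varepsilon,
\]
lies in $Y$, is transverse to $Y'$, and leaves $U$ only at its centre. On this disc $\kappa$ is $z\mapsto\bar z$. It exchanges the upper and lower half-circles from $\varepsilon$ to $-\varepsilon$, and acts trivially on the stalks at both ends. So the parallel transports along the two half-circles are equal, and the monodromy around $Y'$ is trivial.

The extension is unique, hence equivariant. The action of $\kappa$ on its stalks is locally constant along the unitary points of $Y$, which form a connected set. So it is trivial.
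\end{proof}

By an \emph{arrangement} we mean a finite set $\cA$ of unitary cosets which contains $T$ and is closed under taking components of intersections. For $Y\in\cA$, the stratum $Y^\circ$ is the complement in $Y$ of the smaller members of $\cA$ contained in it. The strata form a partition of $T$.

\begin{proposition}\label{prop:arrangement}
There is an arrangement $\cA$ such that, for each $Y\in\cA$ and each $i$, the sheaf $\cF^i|_{Y^\circ}$ is the restriction of a local system on $Y$.
\end{proposition}

\begin{proof}
For a unitary coset $Y$, let $\Sigma(Y)$ be the set of points near which some $\cF^i|_Y$ is not locally constant. It is closed and is a union of strata of a Whitney stratification, so it is a proper Zariski closed subset of $Y$. By~\eqref{eq:conic} and Lemma~\ref{lem:cosets}, its components are unitary cosets. So are the components of an intersection of unitary cosets.

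Let $\cA$ be the smallest set that contains $T$ and, together with $Y$ and $Y'$, the components of $\Sigma(Y)$ and of $Y\cap Y'$. Each new member comes from members of larger dimension, so $\cA$ is finite. Each $\cF^i|_{Y^\circ}$ is a local system, and it extends to $Y$ by Lemmas~\ref{lem:unitary} and~\ref{lem:extension}.
\end{proof}

\subsection{The Hodge-Tate property}
Hodge-Tate structures are closed under subobjects, quotients and extensions. A finite union of translated subtori of a torus has Hodge-Tate $H^\bullet_c$, by Mayer-Vietoris and induction. Hence so does its complement.

\begin{theorem}\label{thm:main}
Let $Z'\subset Z\subset M$ be rotation-stable. Then $H^\bullet_c(Z\setminus Z',\QQ)$ is Hodge-Tate. So is $H^\bullet_c(Z_t,\QQ)$ for every $t\in T$.
\end{theorem}

\begin{proof}
By the long exact sequence we may assume $Z'=\emptyset$. The space $Z$ is the quotient of $\widetilde Z$ by the finite group that reorders the eigenvalues, so $H^\bullet_c(Z)$ is a sub-MHS of $H^\bullet_c(\widetilde Z)$. It thus suffices to treat $f^{-1}(Y^\circ)$ for each stratum of Proposition~\ref{prop:arrangement}.

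We use mixed Hodge modules \cite{Sa90}, which give back Deligne's MHS \cite{Sa00}. The complex $Rf_!\QQ$ restricted to $Y^\circ$ underlies a complex of mixed Hodge modules, and has locally constant cohomology. Its cohomology objects are therefore admissible graded-polarizable variations of MHS \cite[Theorem~3.27]{Sa90}, with fibres $H^i_c(Z_t,\QQ)$. The stratum is connected and contains a unitary point. By Lemma~\ref{lem:unitary} all these fibres are Hodge-Tate, which is the second assertion.

It remains to show that $H^\bullet_c(Y^\circ,\mathbb V)$ is Hodge-Tate for each weight-graded piece $\mathbb V$ of these variations. Such a $\mathbb V$ has a single Hodge type $(k,k)$, so its polarization is definite. Its monodromy also preserves a lattice, since $\mathbb V$ is a subquotient of $\cF^i\otimes\QQ$. So the monodromy is finite. By Proposition~\ref{prop:arrangement} it factors through $\pi_1(Y)$.

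Hence $\mathbb V$ becomes a sum of copies of $\QQ(-k)$ on a connected finite \'etale cover $\pi:Y_1\to Y$, and $Y_1$ is again a torus. Then $H^\bullet_c(Y^\circ,\mathbb V)$ is a direct summand of a sum of copies of $H^\bullet_c(\pi^{-1}(Y^\circ),\QQ)(-k)$. This is Hodge-Tate, because $\pi^{-1}(Y^\circ)$ is the complement of finitely many translated subtori of $Y_1$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:HT} and~\ref{thm:walls}]
We may assume $\dim X>0$, and take $C$ as in \S~\ref{sec:curve}. By Proposition~\ref{prop:X} and Lemmas~\ref{lem:stable} and~\ref{lem:reducible}, the variety $M(X,G)$, its components, and their intersections with finite unions of sets $Z_V$ are rotation-stable. Apply Proposition~\ref{prop:arrangement} and Theorem~\ref{thm:main}.
\end{proof}

\section{Galois representations}\label{sec:Galois}

We fix $\Qbar\subset\CC$ and a prime $\ell$. Let $c\in\Gal(\Qbar/\QQ)$ be complex conjugation.

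\subsection{The action of complex conjugation}
Assume that $G\subset\GL_n$ is defined over $\QQ$ and stable under transposition. Then $M$ is defined over $\QQ$. On $M$ and on $T$ we have $\kappa=\iota c$, where $\iota$ is the involution over $\QQ$ given by $\rho\mapsto{}^t\rho^{-1}$ and $t\mapsto t^{-1}$.

\begin{proposition}\label{prop:CM}
Let $Z'\subset Z$ be rotation-stable and defined over $\QQ$, and let $S:=Z\setminus Z'$. Then $c$ commutes with $\Gal(\Qbar/\QQ)$ on the semisimplification of $H^\bullet_c(S_{\Qbar},\QQ_\ell)$.
\end{proposition}

\begin{proof}
The sets $Z,Z'$ are stable under $\kappa$ and $c$, hence under $\iota$. The group $\Gal(\Qbar/\QQ)\times\langle\iota\rangle$ acts on their cohomology. Since $\iota$ is central, it suffices to show that $\kappa=\iota c$ acts by a sign on each irreducible constituent for this group. As in Theorem~\ref{thm:main}, we reduce to $\widetilde Z$, and then by the Leray spectral sequence to $H^\bullet_c(T_{\Qbar},R^if_!\QQ_\ell)$.

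Call an $\iota$-equivariant constructible $\QQ_\ell$-sheaf $\cF$ on $T_\QQ$ \emph{good} if, on $T(\CC)$, it is constructible for some arrangement and $\kappa$ acts trivially on its stalks at unitary points. The sheaves $R^if_!\QQ_\ell$ are good. We prove the claim for $H^\bullet_c(T_{\Qbar},\cF)$ for all good $\cF$, by induction on the dimension $d$ of the closure $B$ of its support.

Let $\nu:Y\to T$ be the normalization of the $d$-dimensional part of $B$. Over $\CC$ it is a disjoint union of unitary cosets. Let $U\subset B$ be the largest open set that is smooth of dimension $d$ and on which $\cF$ is lisse. It is defined over $\QQ$, stable under $\iota$, and a union of strata. We view it as a dense open subset of $Y$. By Lemma~\ref{lem:extension}, the direct image $\mathbb L$ of $\cF|_U$ on $Y$ is lisse and $\nu_*\mathbb L$ is good.

The extension by zero of $\cF|_U$ is a subsheaf of both $\cF$ and $\nu_*\mathbb L$. The two quotients are good, with supports of dimension less than $d$. So it is enough to treat $H^\bullet_c(Y_{\Qbar},\mathbb L)$. Each component of $Y(\CC)$ is the product of its set of unitary points with $\RR^d$. The involution $\kappa$ is trivial on the first factor and on $\mathbb L$ over it, and is $-\id$ on the second factor. So it acts on $H^\bullet_c(Y_{\Qbar},\mathbb L)$ by $(-1)^d$.
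\end{proof}

\subsection{From Hodge numbers to numbers of points}
For a variety $S$ over $\QQ$, we compute $|S(\FF_q)|$ with any model of finite type over $\ZZ$. The choice affects only finitely many characteristics.

\begin{proposition}[{Compare \cite{KW}}]\label{prop:points}
Let $S$ be a variety over $\QQ$ such that $H^\bullet_c(S(\CC),\QQ)$ is Hodge-Tate. Then $|S(\FF_q)|$ is a Frobenius polynomial. If $S$ also satisfies the conclusion of Proposition~\ref{prop:CM}, it is split by a CM field.
\end{proposition}

\begin{proof}
There is a bounded complex $Y_\bullet$ of smooth projective varieties over $\QQ$, whose differentials are integral combinations of morphisms, and a spectral sequence
\[
E_1^{j,w}=H^w(Y_j)\Longrightarrow H^{j+w}_c(S)
\]
in Betti and in \'etale cohomology, with $E_2^{j,w}=\Gr^W_wH^{j+w}_c(S)$ \cite{GNPP,GS}. By hypothesis, the complex $H^w(Y_\bullet)$ is exact for odd $w$, and its cohomology has type $(k,k)$ for $w=2k$. Let $\chi_k$ be the character of the virtual Galois representation $\sum_j(-1)^jH^{2k}(Y_{j,\Qbar},\QQ_\ell)(k)$. Let $F_p$ be a geometric Frobenius. For all large $p$ the trace formula gives
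\begin{equation}\label{eq:trace}
|S(\FF_{p^r})|=\sum_k\chi_k(F_p^r)\,p^{rk}\qquad(r\geq1).
\end{equation}

Let $p\neq\ell$ be a prime where all the $Y_j$ have good reduction. Consider
\[
R_k(z):=\prod_j\det\bigl(1-zF_p\bigm|H^{2k}(Y_{j,\Qbar},\QQ_\ell)\bigr)^{(-1)^j}\in\QQ(z).
\]
By the Weil conjectures, its inverse zeros and poles $\alpha$ form a Galois-stable set of algebraic integers of modulus $p^k$. By Katz-Messing \cite{KaMe}, $R_k$ can also be computed in crystalline cohomology.

By the comparison theorems \cite{Fal}, $H^{2k}(Y_{\bullet,\Qbar},\QQ_p)$ is a complex of representations that are crystalline at $p$, and its cohomology groups have the single Hodge-Tate weight $k$. By weak admissibility, the crystalline Frobenius of these groups has the single slope $k$. The functor $D_{\mathrm{cris}}$ is exact on crystalline representations, so the alternating product $R_k$ can be computed on these groups. Hence every $\alpha$ has $p$-adic valuation $k$. By Galois stability this holds at every place above $p$. So $\alpha/p^k$ is an algebraic integer all of whose conjugates have modulus $1$, that is, a root of unity.

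It follows that $\chi_k(F_p)$ is a rational integer, bounded by $\sum_j\dim H^{2k}(Y_j)$. By the Chebotarev theorem and continuity, $\chi_k$ takes finitely many values, so it is locally constant. Thus
\[
\{g\in\Gal(\Qbar/\QQ)\mid\chi_k(gh)=\chi_k(h)\text{ for all }h\text{ and }k\}
\]
is an open normal subgroup. Let $E$ be its fixed field. By~\eqref{eq:trace}, the polynomials $P_\sigma(t):=\sum_k\chi_k(\sigma^{-1})t^k$ have the required property.

Finally, $\chi_k$ is a combination of characters of Tate twists of constituents of $H^\bullet_c(S_{\Qbar},\QQ_\ell)$. Under the additional hypothesis, $c$ is therefore central in $\Gal(E/\QQ)$. Then $E(i)$ is a CM field.
\end{proof}

\section{Application to finite quotients of fundamental groups}\label{sec:application}

In this section $\Gamma$ is the fundamental group of a connected normal variety $X$.

\subsection{Absolutely irreducible representations}
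We consider a group $G$ and representations $V_1,\dots,V_k$ over $\QQ$, in one of two cases:
\begin{enumerate}
\item[(a)] $G$ is $\GL_n$ or $\SL_n$, and $V_1$ is the standard representation;
\item[(b)] $G$ is a simply connected almost simple Chevalley group, and $V_1$ is its Lie algebra $\mathfrak g$.
\end{enumerate}
In case (b) too, $G$ has an embedding over $\QQ$ in some $\GL_n$ that is stable under transposition. Indeed, a faithful representation has a positive definite rational contravariant form \cite{St}. By the four squares theorem, the sum of four copies of it has a rational orthonormal basis. We fix models of all these data over some ring $\ZZ[1/N]$. Let $G^{\mathrm{ad}}$ be the adjoint group.

\begin{proposition}\label{prop:irreducible}
The number of homomorphisms $\Gamma\to G(\FF_q)$ that act absolutely irreducibly on each $V_i$, divided by $|G^{\mathrm{ad}}(\FF_q)|$, is a Frobenius polynomial split by a CM field.
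\end{proposition}

\begin{proof}
We may assume $\dim X>0$. These homomorphisms are the $\FF_q$-points of an open subscheme $R$ of $\Hom(\Gamma,G)$. Over $\QQ$ it is the preimage of
\[
S:=M(X,G)\setminus(Z_{V_1}\cup\dots\cup Z_{V_k}).
\]
By Schur's lemma for $V_1$, the group $G^{\mathrm{ad}}$ acts freely on $R_\QQ$. All orbits in $R_\QQ$ then have the same dimension, so they are closed. By Luna's slice theorem, $(R_\QQ)_{\mathrm{red}}\to S$ is a $G^{\mathrm{ad}}$-torsor. This remains true modulo all large primes, and Lang's theorem gives
\[
|R(\FF_q)|=|G^{\mathrm{ad}}(\FF_q)|\cdot|S(\FF_q)|.
\]
We conclude by Theorem~\ref{thm:HT} and Propositions~\ref{prop:CM} and~\ref{prop:points}.
\end{proof}

For $G=\GL_n$ this is Theorem~\ref{thm:count}(1).

\subsection{Surjections onto Chevalley groups}
Let $G\subset\GL_n$ be as in case (b). By Jordan's theorem there is a constant $J$ such that every finite subgroup of $\GL_n(\CC)$ has an abelian subgroup of index at most $J$. Fix an irreducible representation $V$ of $G$ of dimension greater than $J$.

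\begin{lemma}\label{lem:Nori}
For all large primes $p$, a subgroup $H\subset G(\FF_p)$ equals $G(\FF_p)$ if and only if it acts absolutely irreducibly on $\mathfrak g$ and on $V$.
\end{lemma}

\begin{proof}
For large $p$, the reductions of $\mathfrak g$ and $V$ are absolutely irreducible with restricted highest weights. So they remain absolutely irreducible for $G(\FF_p)$ \cite{St}.

Conversely, let $H$ act absolutely irreducibly on both. If $p$ did not divide $|H|$, then $H$ would lift to $\GL_n(\ZZ_p)$. It would have an abelian subgroup of index at most $J$, and no absolutely irreducible representation of dimension greater than $J$. So $H$ has elements of order $p$.

For a finite group $B$, let $B^+$ be the subgroup generated by its elements of order $p$. Let $\widetilde H\subset\GL_n$ be the algebraic group generated by the one-parameter groups $t\mapsto\exp(t\log h)$, for $h\in H$ of order $p$. Nori's theorem \cite[Theorem~B]{Nor} states that $H^+=\widetilde H(\FF_p)^+$ when $p$ is large in terms of $n$.

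The equations of $G$, evaluated on $\exp(t\log h)$, are polynomials in $t$ of bounded degree that vanish on $\FF_p$. So $\widetilde H\subset G$ for large $p$. The Lie algebra of $\widetilde H$ is a non-zero $H$-submodule of $\mathfrak g$, so $\widetilde H=G$. Thus $H$ contains $G(\FF_p)^+$, which is $G(\FF_p)$ because $G$ is simply connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(2)]
Apply Proposition~\ref{prop:irreducible} to $\mathfrak g$ and $V$, then use Lemma~\ref{lem:Nori} and the equality $|G^{\mathrm{ad}}(\FF_p)|=|G(\FF_p)|$.
\end{proof}

\subsection{Consequences}\label{sec:consequences}
The numbers counted above depend only on the profinite completion of $\Gamma$. So they restrict algebraic fundamental groups as well as topological ones. Here is a simple instance.

\begin{corollary}\label{cor:obstruction}
Let $\Pi$ be a finitely generated group. Assume that, for some $n$, the variety $S$ of irreducible $\SL_n$-characters of $\Pi$ has dimension one and has a component of positive geometric genus. Then the profinite completion of $\Pi$ is not the algebraic fundamental group of any normal complex variety.
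\end{corollary}

\begin{proof}
The torsor argument of Proposition~\ref{prop:irreducible} applies to any finitely generated group. So if the conclusion failed, $|S(\FF_q)|$ would be a Frobenius polynomial. Fix a large prime $p$, and let $q=p^r$ with $r$ running over the multiples of a sufficiently divisible integer. If $S$ has $b$ components of dimension one, then
\[
|S(\FF_q)|-bq=-\sum_i\alpha_i^r+O(1),
\]
where the sum is non-empty and $|\alpha_i|=\sqrt p$. The right-hand side is unbounded and is $O(\sqrt q)$. So it is not a polynomial in $q$.
\end{proof}

We end with three comments.
\begin{enumerate}
\item For the group of the figure-eight knot, the irreducible $\SL_2$-characters form an open subset of the curve $w^2=(x^2-1)(x^2-5)$, of genus one. This group is known not to be quasi-projective for other reasons. It shows that Corollary~\ref{cor:obstruction} can apply to a variety of characters that has no singular point.

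\item Every finitely presented group is the fundamental group of an irreducible projective variety \cite{Si11}. By the previous example, Theorems~\ref{thm:count} and~\ref{thm:HT} cannot be extended to non-normal varieties.

\item Every Galois CM field $E$ is needed in Theorem~\ref{thm:count}. Take a hermitian form of rank $4$ over $E$, of signature $(2,2)$ at one archimedean place and definite at the others. Let $\Gamma$ be a torsion-free arithmetic subgroup of its special unitary group. It is the fundamental group of a smooth quasi-projective variety. By Margulis superrigidity it has finitely many irreducible characters of degree $4$, and the tautological one generates $E$. For $n=4$ the count is the number of these characters fixed by Frobenius, so any field that splits it contains $E$.
\end{enumerate}

\end{document}
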